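\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Lipschitz norms and flexible exponents of simply connected spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked how the homotopy class of a map $f:X\to Y$ between finite complexes constrains its Lipschitz constant. For every simply connected $Y$, formal or not, we show that the least Lipschitz constant in the class of $f$ equals an algebraic height of $f$, up to a subpolynomial factor.

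This determines the exponents of distortion and growth in homotopy groups, the exponent of optimal nullhomotopies, and the flexible exponent of every closed simply connected manifold. The first two are integers and the last two are rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ and $Y$ are connected finite complexes with piecewise Euclidean metrics, or compact Riemannian manifolds, and $Y$ is simply connected.

The flexible exponent $\alpha(M)$ of a closed oriented manifold $M$ is the infimum of the numbers $\alpha\geq 0$ for which $L$-Lipschitz self-maps of $M$ have degree $O(L^\alpha)$. It was computed for geometric $3$-manifolds in \cite{DLWWW}, and for the remaining $3$-manifolds by Lin, Sun and Wang \cite{LSW}. In \cite{LSW} the upper bound comes from homology, and most of the work goes into building maps that attain it. This is one instance of a problem that goes back to Gromov \cite{Gr1,Gr2}: to compute the following quantity by algebraic topology.

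\begin{defn}
The Lipschitz norm of the homotopy class of $f:X\to Y$ is
\[\lip[f]:=\max\{1,\ \inf\{\lip(g)\mid g\simeq f\}\}.\]
\end{defn}

Gromov obtained lower bounds for $\lip[f]$ by pulling back differential forms, and conjectured that such bounds are sharp. In particular, he conjectured that for $\beta\in\pi_n(Y)$ in the kernel of the rational Hurewicz map one has $\lip[k\beta]=O(k^{1/(n+1)})$. See \cite{Ma1,BM} for a discussion. The following results are known.
\begin{itemize}
\item Manin's shadowing principle \cite{Ma1} turns the computation of $\lip[f]$ into an infinite dimensional problem about differential forms. It gives polynomial bounds on homotopies for all $Y$.
\item Berdnikov and Manin \cite{BM} introduced a class of formal spaces called scalable. For these targets, and simply connected domains, they computed $\lip[f]$ from minimal models. They also showed that Gromov's conjecture fails, as stated, for a formal space that is not scalable.
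\item For formal $Y$, Berdnikov, Guth and Manin \cite{BGM} constructed self-maps and nullhomotopies that are optimal up to powers of $\log L$. They also constructed efficient rescaling self-maps of non-formal manifolds with positive weights \cite[Section 7]{BGM}.
\end{itemize}
For general non-formal targets, as far as we know, even the exponent of $\lip[k\beta]$ was undetermined.

In this paper we compute $\lip[f]$ up to a subpolynomial factor, for all $X$, $Y$ and $f$. We use the filtered model $m:(\Lambda V,D)\to\Omega(Y)$ of Halperin and Stasheff \cite{HS}. This is a Sullivan model, not necessarily minimal, in which each generator $v$ has an integer weight $w(v)\geq\deg v$. The \emph{height} $h(f)$ is the infimum of the numbers $R\geq1$ such that $f^*m$ is homotopic to a morphism $\varphi$ with
\[\|\varphi(v)\|\leq R^{w(v)}\quad\text{for all generators }v.\]
Here $\varphi$ is required to lie in a fixed finite dimensional real algebraic variety; see Definition \ref{height}. When $X$ is a sphere, computing $h(f)$ is linear algebra.

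\begin{thm}\label{main}
There is a constant $C=C(X,Y)$ such that every map $f:X\to Y$ satisfies
\[C^{-1}h\ \leq\ \lip[f]\ \leq\ C\,h\,\exp\big(C(\log\log(h+2))^2\big),\qquad h=h(f).\]
\end{thm}

An unbounded factor is necessary. The rescaling self-maps of $\#^4\mathbb{C}P^2$ of degree $t^4$ given by \cite{Ma2} have height $O(t)$, while their Lipschitz norm is at least a constant times $t(\log t)^{1/8}$ by \cite{BGM}. We do not know whether a power of $\log h$ always suffices.

Our first application shows that Gromov's conjecture is true at the level of exponents. The weights induce a decreasing filtration $F^w$ of $\pi_n(Y)\otimes\R$, defined in Section \ref{exponents}. Here $F^n$ is the whole space and $F^{n+1}$ is the kernel of the Hurewicz map.

\begin{thm}\label{distortion} Let $n\geq2$.
\begin{enumerate}
\item If the image of $\beta\in\pi_n(Y)$ lies in $F^w\setminus F^{w+1}$, then $\lip[k\beta]=k^{1/w+o(1)}$ as $k\to\infty$.
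\item The number of elements of $\pi_n(Y)$ with an $L$-Lipschitz representative is $L^{r+o(1)}$, where $r=\sum_w w\cdot\dim(F^w/F^{w+1})$.
\end{enumerate}
\end{thm}

The new content is the existence of efficient maps. Obstructions of this kind go back to \cite{Gr1}; see also \cite{El} for an approach through iterated integrals.

Next, let $N_{X,Y}(L)$ be the infimum of the numbers $N\geq L$ such that each nullhomotopic $L$-Lipschitz map $X\to Y$ has an $N$-Lipschitz extension to the cone $CX$. Manin proved that $N_{X,Y}(L)=O(L^2)$ \cite[Theorem A]{Ma1}.

\begin{thm}\label{null}
There is a rational number $q=q(X,Y)\in[1,2]$ such that $N_{X,Y}(L)=L^{q+o(1)}$.
\end{thm}

Finally we return to self-maps. For $f:Y\to Y$, let $\rho_k(f)$ be the spectral radius of $f^*$ on $H^k(Y;\R)$, and put $\rho(f)=\max\{1,\max_{k\geq1}\rho_k(f)^{1/k}\}$.

\begin{thm}\label{selfmaps}\
\begin{enumerate}
\item Every map $f:Y\to Y$ satisfies $\lim_{j\to\infty}\lip[f^j]^{1/j}=\rho(f)$.
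\item Let $M$ be a closed simply connected manifold. Then
\[\alpha(M)=\max\Big\{\frac{\log|\deg f|}{\log\rho(f)}\ \Big|\ f:M\to M,\ |\deg f|\geq2\Big\},\]
where the empty maximum is $0$. This number is rational. It is the value of the linear program \eqref{LP}, which depends only on the rational homotopy type of $M$.
\end{enumerate}
\end{thm}

For manifolds with positive weights, lower bounds of the type in (2) are in \cite[Section 7]{BGM}.

The idea of the proof of Theorem \ref{main} is as follows. On a single cell, a morphism of large size $R$ looks like a morphism for the formal space with the same cohomology ring as $Y$, with relative error $1/R$. We can therefore use the nullhomotopies of \cite{BGM} in that formal space to spread the morphism evenly over a finer grid, and then correct the error. Refining the grid magnifies the error, so one step refines only by a small power of $R$. After $O(\log\log R)$ steps the morphism has bounded size on each cell, and the shadowing principle applies.

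Section \ref{basics} defines the height. Section \ref{bounds} deduces Theorem \ref{main} from a relative statement, Theorem \ref{technical}. Sections \ref{exponents} and \ref{flexible} contain the applications, and Section \ref{construction} proves Theorem \ref{technical}. The only quantitative results used in that proof are Theorems \ref{shadow} and \ref{BGMnull}, due to Manin and to Berdnikov--Guth--Manin.

\section{The height of a homotopy class}\label{basics}

We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends only on the spaces and models under discussion. We write $a\asymp b$ if $a\lesssim b\lesssim a$, and $I=[0,1]$. Our reference for rational homotopy theory is \cite{FHT}.

\subsection{Forms and models}

Let $\Omega(X)$ be the algebra of flat forms on $X$, that is, bounded forms with bounded differential, compatible along faces. We write $\|\cdot\|$ for the $L^\infty$ norm. We use the following standard facts; see \cite{Whi} and \cite[Section 2]{BM}.
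\begin{itemize}
\item $\Omega(X)$ is complete for the norm $\|\omega\|+\|d\omega\|$, and contains the piecewise polynomial forms as a quasi-isomorphic subalgebra. Forms can be glued along subcomplexes and extended from subcomplexes.
\item An $L$-Lipschitz map $f$ induces a morphism of differential algebras, and $\|f^*\omega\|\leq L^k\|\omega\|$ for $k$-forms.
\item Integration along a Lipschitz homotopy from $f_0$ to $f_1$ gives an operator $H$ with $dH+Hd=f_1^*-f_0^*$ and $\|H\omega\|\lesssim\|\omega\|$. The form $H\omega$ vanishes on any subcomplex where the homotopy is stationary.
\end{itemize}

By \cite[Sections 3 and 4]{HS}, the minimal model $(\Lambda V,D_0)$ of the algebra $H^*(Y;\Q)$ has a second, lower grading by non-negative integers. The differential $D_0$ decreases the lower degree by one, and the cohomology is concentrated in lower degree zero. Moreover, there is a differential $D$ on $\Lambda V$ such that $D-D_0$ decreases the lower degree by at least two and $(\Lambda V,D)$ is a Sullivan model of $Y$. We fix a model map $m:(\Lambda V,D)\to\Omega(Y)$ with values in rational polynomial forms.

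The space $V$ is of finite type and lies in degrees $\geq2$. Fix a bihomogeneous basis of $V$, and call its elements generators. A generator $v$ of degree $|v|$ and lower degree $\ell(v)$ has \emph{weight}
\[w(v)=|v|+\ell(v).\]
Weights add under products. The properties above then give:
\begin{itemize}
\item[(M1)] $D_0$ preserves weight and $D-D_0$ strictly decreases it. Both $D_0v$ and $Dv$ are polynomials in generators of weight less than $w(v)$.
\item[(M2)] The cohomology of the weight $w$ part of $(\Lambda V,D_0)$ is concentrated in degree $w$.
\end{itemize}

\subsection{Sizes and heights}

Let $\delta$ be $D$ or $D_0$. A \emph{$\delta$-morphism on $X$} is a morphism of differential graded algebras $(\Lambda V,\delta)\to\Omega(X)$. It vanishes on all but finitely many generators. A \emph{homotopy} is a $\delta$-morphism on $X\times I$. It is \emph{rel $A$} if its restriction to $A\times I$ is pulled back from $A$. This gives the same relation as the usual definition with $\Omega(X)\otimes\Lambda(t,dt)$, since homotopy of maps out of a Sullivan algebra does not depend on the choice of path object.

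For $K\geq1$, define
\[s_K(\varphi)=\max_v\big(K^{\ell(v)}\|\varphi(v)\|\big)^{1/w(v)},\qquad s(\varphi)=s_1(\varphi),\qquad \Dil(\varphi)=\max_v\|\varphi(v)\|^{1/|v|}.\]
We call $s(\varphi)$ the \emph{size} of $\varphi$. Clearly $s\leq s_K$, and pulling back by a fixed Lipschitz map increases each of these numbers by at most a constant factor. From the definitions,
\begin{equation}\label{compare}
s_K(\varphi)\leq K\iff\Dil(\varphi)\leq K,\qquad\text{and}\qquad s_K(\varphi)\leq\max\{K,\Dil(\varphi)\}.
\end{equation}

Let $A\subset X$ be a subcomplex, possibly empty or disconnected. A \emph{coefficient system} on $(X,A)$ is a sequence $E_1\subset E_2\subset\cdots$ of finite dimensional subcomplexes of $\Omega(X)$ such that $E_aE_b\subset E_{a+b}$, and such that the inclusions $E_w\to\Omega(X)$ and $E_w|_A\to\Omega(A)$ are quasi-isomorphisms.

Such systems exist. In a complex with finite dimensional cohomology, every finite dimensional subspace lies in a finite dimensional quasi-isomorphic subcomplex: add differentials, then cohomology representatives, and then primitives for a basis of the kernel on cohomology. By induction on $w$ this gives a system $E^A_w$ on $A$. The same argument, applied inside the complexes $\{\omega\in\Omega(X)\mid\omega|_A\in E^A_w\}$, gives a system on $X$ restricting onto it.

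Fix a coefficient system. A $\delta$-morphism $\varphi$ is \emph{algebraic} if $\varphi(v)\in E_{w(v)}$ for all $v$. The algebraic morphisms form a finite dimensional real affine variety.

\begin{defn}\label{height}
The height of a Lipschitz map $f:X\to Y$, or of its homotopy class, is
\[h(f):=\inf\{\max\{1,s(\varphi)\}\mid\varphi\text{ is an algebraic $D$-morphism homotopic to }f^*m\}.\]
\end{defn}

Lemma \ref{straighten} will show that $h(f)$ is finite, and that changing the coefficient system changes it by a bounded factor.

\subsection{Spheres and cones}\label{cones}

On $S^n$, $n\geq2$, we take every $E_w$ to be spanned by $1$ and a volume form $\vol$ of integral $1$. Let $C_n=\Hom(V^n,\R)$, with boundary map dual to the linear part of $\delta$. The algebraic morphisms on $S^n$ are then the $\sigma_c$, where $c\in C_n$ is a cycle and
\[\sigma_c(v)=c(v)\vol\ \text{ if }|v|=n,\qquad\sigma_c(v)=0\ \text{ otherwise}.\]
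The map $c\mapsto\sigma_c$ identifies $H_n(C_*)$ with the group of homotopy classes of $\delta$-morphisms on $S^n$. For $\delta=D$ this group is $\pi_n(Y)\otimes\R$. For $\delta=D_0$ it is $C_n$ itself, by minimality.

A morphism vanishes on the generators over any complex of dimension $\leq1$. So morphisms and homotopies can always be glued at a wedge point. It follows that homotopy classes of $\delta$-morphisms on the suspension $\Sigma X$ form a group under concatenation. If $\Phi$ is a morphism on $CX$ and $\sigma$ is one on $\Sigma X$, let $\Phi\cdot\sigma$ be their pullback by the pinch map $CX\to CX\vee\Sigma X$. It agrees with $\Phi$ on $X$, and
\[s_K(\Phi\cdot\sigma)\lesssim\max\{s_K(\Phi),s_K(\sigma)\}.\]
Two morphisms $\Phi,\Phi'$ on $CX$ that agree on $X$ glue to a morphism $\sigma$ on $\Sigma X$, which we call their \emph{difference}. Then $\Phi'\simeq\Phi\cdot\sigma$ rel $X$, because both sides are pullbacks of $\sigma$ by maps $CX\to\Sigma X$ that are homotopic rel $X$.

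\section{Lower and upper bounds of Lipschitz norms}\label{bounds}

The lower bound follows from Gromov's method of taking bounded primitives, once we keep track of weights.

\begin{lem}\label{straighten}
Fix a coefficient system on $(X,A)$. Let $R\geq1$, and let $\varphi$ be a $\delta$-morphism on $X$ with $s(\varphi)\leq R$ and $\varphi(v)|_A\in E_{w(v)}|_A$ for all $v$. Then $\varphi$ is homotopic rel $A$ to an algebraic morphism $\varphi'$, by a homotopy $\Phi$ with $s(\Phi)\lesssim R$. In particular, $s(\varphi')\lesssim R$.
\end{lem}

\begin{proof}
We define $\Phi(v)$ by induction on $w=w(v)$. By (M1), the closed form $\omega=\Phi(\delta v)$ is already defined, and $\|\omega\|\lesssim R^w$. Let $t$ be the coordinate on $I$, and put $\eta=\varphi(v)+\int_0^t\omega$. Then $d\eta=\omega$ and $\|\eta\|\lesssim R^w$, and $\eta|_{A\times I}$ is pulled back from $A$. The form $\eta_1=\eta|_{X\times1}$ satisfies
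\[d\eta_1=\varphi'(\delta v)\in E_w,\qquad\eta_1|_A\in E_w|_A.\]

The complexes $\Omega(X)/E_w$ and $\Omega(A)/(E_w|_A)$ are acyclic, hence so is the kernel of the surjection between them. Therefore every form $\eta_1$ with the two displayed properties can be written as $e+d\xi$, with $e\in E_w$ and $\xi|_A=0$. These forms make up a closed subspace of $\Omega(X)$, so the open mapping theorem lets us arrange that
\[\|e\|+\|\xi\|+\|d\xi\|\lesssim\|\eta_1\|+\|d\eta_1\|\lesssim R^w.\]
Now set $\Phi(v)=\eta-d(t\xi)$ and $\varphi'(v)=e$.
\end{proof}

From now on, $\Theta$ denotes a function of the form $\Theta(L)=CL\exp(C(\log\log(L+2))^2)$. Note that $\Theta(L)=L^{1+o(1)}$. The upper bound is a special case of the following theorem, which we prove in Section \ref{construction}.

\begin{thm}\label{technical}
Given $(X,A)$ and $Y$, there is a function $\Theta$ with the following property. Let $L\geq1$, and let $f:X\to Y$ be a Lipschitz map whose restriction to $A$ is $L$-Lipschitz. Let $\varphi$ be a $D$-morphism with $s(\varphi)\leq L$ that is homotopic to $f^*m$ rel $A$. Then $f$ is homotopic rel $A$ to a map $g$ such that:
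\begin{enumerate}
\item $\lip(g)\leq\Theta(L)$;
\item $g^*m$ is homotopic to $\varphi$ rel $A$ by a homotopy of size at most $\Theta(L)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
If $g\simeq f$ is $L$-Lipschitz with $L\geq1$, then $\Dil(g^*m)\lesssim L$. So $s(g^*m)\lesssim L$ by \eqref{compare}, and $h(f)\lesssim L$ by Lemma \ref{straighten}. For the upper bound, apply Theorem \ref{technical} with $A=\emptyset$ and $L=2h(f)$.
\end{proof}

\section{Exponents of distortion, growth and nullhomotopies}\label{exponents}

Let $F^wC_n$ consist of the functionals that vanish on all generators of weight less than $w$. Let $F^w\subset\pi_n(Y)\otimes\R=H_n(C_*)$ consist of the classes of cycles in $F^wC_n$. This filtration is defined over $\Q$, and $F^n$ is the whole space.

Let $W_w\subset\Lambda V$ be the span of the monomials of weight at most $w$. It is finite dimensional and $D$-invariant. By (M1) and (M2),
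\begin{equation}\label{acyclic}
H^k(\Lambda V/W_w,D)=0\quad\text{for }k\leq w.
\end{equation}
Thus every class in $H^n(Y;\Q)$ is represented in $W_n$. Conversely, every generator of degree $n$ and weight $n$ is closed, since $W_n$ is zero in degree $n+1$. So $\sigma_c$ vanishes on $H^n(Y;\Q)$ exactly when $c\in F^{n+1}C_n$. This shows that $F^{n+1}$ is the kernel of the Hurewicz map.

\begin{proof}[Proof of Theorem \ref{distortion}]
Choose a rational basis $\beta_i$ of $\pi_n(Y)\otimes\R$ and integers $w_i$ such that each $F^w$ is spanned by the $\beta_i$ with $w_i\geq w$. Represent $\beta_i$ by a cycle $c_i\in F^{w_i}C_n$. We claim that an element of $\pi_n(Y)$ with image $\sum x_i\beta_i$ has height
\begin{equation}\label{box}
h\asymp\max\{1,\max_i|x_i|^{1/w_i}\}.
\end{equation}

If $R\geq1$ and $|x_i|\leq R^{w_i}$ for all $i$, then $c=\sum x_ic_i$ satisfies $|c(v)|\lesssim R^{w(v)}$, because $c_i(v)=0$ unless $w(v)\geq w_i$. Conversely, regard $x_i$ as a linear function of a representing cycle $c$. It vanishes on the cycles in $F^{w_i+1}C_n$, so it is a linear combination of the numbers $c(v)$ with $w(v)\leq w_i$. Hence $s(\sigma_c)\leq R$ implies $|x_i|\lesssim R^{w_i}$. This proves \eqref{box}.

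In case (1), \eqref{box} gives $h(k\beta)\asymp k^{1/w}$. Since $\pi_n(Y)$ maps onto a lattice with finite kernel, \eqref{box} also shows that the number of elements of height at most $R$ is $\asymp R^{\sum w_i}$. Both statements now follow from Theorem \ref{main}.
\end{proof}

A nullhomotopy made of forms need not be homotopic to a genuine one. The next lemma corrects this at bounded cost.

\begin{lem}\label{round}
Every $D$-morphism $\sigma$ on $\Sigma X$ is homotopic to a concatenation $\gamma^*m\cdot\tau$, where $\gamma:\Sigma X\to Y$ is a Lipschitz map and $s(\tau)\lesssim1$.
\end{lem}

\begin{proof}
The algebra $(\Lambda V,D)$ is the tensor product of a minimal model of $Y$ and a contractible algebra \cite[Theorem 14.9]{FHT}. So we may work with morphisms from the minimal model.

Suppose $\sigma$ vanishes on its generators of degree less than $k$. Then $\sigma$ sends those of degree $k$ to closed forms, and defines a class $o\in H^k(\Sigma X;\pi_k(Y)\otimes\R)$. This class is additive under concatenation. If it is zero, then $\sigma$ is homotopic to a morphism that also vanishes on the generators of degree $k$.

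Since $\Sigma X$ is rationally a wedge of spheres, we can fix maps $p_i:\Sigma X\to S^k$ such that the classes $p_i^*\vol$ form a basis of $H^k(\Sigma X;\R)$. Write $o=\sum p_i^*\vol\otimes(y_i+z_i)$, where $y_i$ comes from $\pi_k(Y)$ and $z_i$ lies in a fixed bounded set. Then
\[\Big(\prod_ip_i^*\sigma_{y_i}\Big)^{-1}\cdot\sigma\cdot\Big(\prod_ip_i^*\sigma_{z_i}\Big)^{-1}\]
has $o=0$. The first product is the class of a genuine map, and the second has bounded size. Repeating this for $k=2,\ldots,\dim\Sigma X$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
Write $N=N_{X,Y}$, and fix a coefficient system on $(CX,X)$. By Lemma \ref{straighten}, an algebraic morphism on $X$ is nullhomotopic if and only if it has an algebraic extension to $CX$. Let $G(R)$ be the infimum of the numbers $S\geq R$ such that every such morphism of size at most $R$ has an algebraic extension of size at most $S$.

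Let $\varphi$ be such a morphism, with $R\geq1$. Apply Theorem \ref{technical} with $f$ constant. It joins $\varphi$ to $g^*m$ by a homotopy of size at most $\Theta(R)$, where $g$ is nullhomotopic and $\Theta(R)$-Lipschitz. Extend $g$ efficiently over the cone, attach the homotopy as a collar, and apply Lemma \ref{straighten} rel $X$. We get
\begin{equation}\label{GN}
G(R)\lesssim N(\Theta(R)).
\end{equation}

Conversely, let $f:X\to Y$ be $L$-Lipschitz, with $L\geq1$, and let $F:CX\to Y$ be some Lipschitz extension. By Lemma \ref{straighten} and the definition of $G$, the morphism $f^*m$ has an extension $\Phi$ with $s(\Phi)\lesssim G(CL)$. By Section \ref{cones} and Lemma \ref{round}, $\Phi\simeq F^*m\cdot\gamma^*m\cdot\tau$ rel $X$, with $s(\tau)\lesssim1$. So $\Phi\cdot\tau^{-1}$ has size $\lesssim G(CL)$, and is homotopic rel $X$ to the pullback of $m$ by a genuine extension of $f$. Theorem \ref{technical} for the pair $(CX,X)$ gives
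\begin{equation}\label{NG}
N(L)\leq\Theta(C\,G(CL)).
\end{equation}

Up to constants, we may measure algebraic morphisms with Euclidean norms on the spaces $E_w$. Then $G$ is semialgebraic by the Tarski--Seidenberg theorem. It is finite by \eqref{GN} and the bound $N(L)=O(L^2)$. Its Puiseux expansion at infinity gives $G(R)\asymp R^q$ for a rational $q\geq1$. By \eqref{GN} and \eqref{NG}, $N(L)=L^{q+o(1)}$, and hence $q\leq2$.
\end{proof}

For example, let $Y=(S^2\vee S^2)\cup e^5$, with the cell attached along the Whitehead product $[x,[x,y]]$. This product has weight $6$, and it is the boundary of an element of $C_5$ of weight $5$. All other generators of degree $5$ have weight $8$. So $q(S^4,Y)=6/5$.

\section{Flexible exponents of simply connected manifolds}\label{flexible}

\begin{proof}[Proof of Theorem \ref{selfmaps} (1)]
An $L$-Lipschitz self-map acts on $H^k(Y;\R)$ with norm $\lesssim L^k$. So $\lip[f^j]\gtrsim\rho(f)^j$.

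For the converse, choose an endomorphism $F$ of $(\Lambda V,D)$ with $mF\simeq f^*m$. We can arrange that $F(W_w)\subset W_w$ for all $w$. To do this, repeat the proof of Lemma \ref{straighten} without estimates, with $W_w\subset\Lambda V$ in place of $E_w\subset\Omega(X)$ and with polynomial homotopies. That proof uses acyclicity of the quotient only in degree $|v|\leq w(v)$, where \eqref{acyclic} provides it.

Now $F$ acts on $A_w=W_w/W_{w-1}$, which is the weight $w$ part of $(\Lambda V,D_0)$. By \eqref{acyclic}, and since $W_{w-1}$ vanishes in degrees $\geq w$, there are equivariant isomorphisms
\[H^w(A_w)\cong H^w(W_w)\cong H^w(Y;\Q).\]
We show by induction that the spectral radius of $F$ on $A_w$ is at most $\rho(f)^w$. By the inductive hypothesis this bound holds on the decomposable elements of $A_w$. By minimality these include $D_0A_w$. By (M2), $A_w$ has an invariant filtration with quotients $D_0A_w$, $H^w(A_w)$ and $D_0A_w$. This completes the induction.

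So $F$ has spectral radius at most $\rho(f)^w$ on $W_w$, and $s(mF^j)\lesssim j^C\rho(f)^j$, with constants depending on $f$. Since $mF^j\simeq(f^j)^*m$, Theorem \ref{technical} gives $\limsup\lip[f^j]^{1/j}\leq\rho(f)$.
\end{proof}

Let $M$ be a closed simply connected $n$-manifold. Let $\M$ be the subalgebra of its minimal model generated in degrees $\leq n$, so that $H^k(\M)=H^k(M;\Q)$ for $k\leq n$. The automorphisms of $\M$ form a linear algebraic group over $\Q$. Let $T$ be a maximal $\Q$-split torus in this group. Any two such tori are conjugate over $\Q$ \cite[Theorem 15.2.6]{Sp}. Let $\mathcal X_k$ be the set of characters of $T$ occurring in $H^k(M;\Q)$, and let $\chi_M$ be the character of $H^n(M;\Q)$. Define
\begin{equation}\label{LP}
a(M)=\max\{\chi_M(\xi)\mid 0\leq\chi(\xi)\leq k\text{ for all }k\leq n\text{ and }\chi\in\mathcal X_k\},
\end{equation}
where $\xi$ runs over the real span of the cocharacters of $T$. This linear program has integer coefficients, is feasible, and is bounded by $n$. So $a(M)$ is rational and is attained at a rational point.

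We need to realize an optimal point by a map. When all weights are positive, this is done in \cite{Ma2}. We must allow weight zero.

\begin{lem}\label{realize}
Let $\xi$ be a cocharacter of $T$ whose weights on $H^*(M;\Q)$ are non-negative. Then for some integer $t\geq2$ there is a map $f:M\to M$ that induces $\xi(t)$ on $H^*(M;\Q)$.
\end{lem}

\begin{proof}
Choose generators of $\M$ that are weight vectors for $\xi$, and order them by degree. Their weights are non-negative, since the first one of negative weight would be closed and would represent a nonzero class.

We first build a space of finite type on which $\xi$ acts. Let $A^k$ be the simplicial vector space of rational polynomial $k$-forms on the standard simplices, and let $Z^k\subset A^k$ consist of the closed forms. Then $d:A^k\to Z^{k+1}$ is onto, and $Z^k$ is a $K(\Q,k)$. The simplices of Sullivan's realization $\langle\M\rangle$ are the morphisms from $\M$ to the forms on a simplex. After choosing an ordered triangulation, a model map $m_M$ gives a simplicial map $M\to\langle\M\rangle$, which is a rational isomorphism on $\pi_k$ for $k\leq n$.

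For each generator $v$ in turn, of degree $k$, we choose a simplicial subgroup $P_v\subset A^k$, finitely generated in each simplicial degree, such that:
\begin{itemize}
\item[(i)] $P_v$ contains the restrictions of $m_M(v)$ to the simplices of $M$;
\item[(ii)] $dP_v$ contains $\varphi(dv)$ whenever $\varphi$ is a morphism defined on the earlier generators $u$ and satisfies $\varphi(u)\in P_u$;
\item[(iii)] $(P_v\cap Z^k)\otimes\Q\to Z^k$ is a weak equivalence.
\end{itemize}
To find $P_v$, pass to normalized chain complexes by the Dold--Kan correspondence. The forms $\varphi(dv)$ in (ii) generate a subcomplex of finite type. Lift its generators through $d$, add their boundaries, and add the subcomplex generated by (i). Then achieve (iii) by adding finitely many chains of $Z^k$ in each degree: a generator of its homology, and chains that kill the kernel on rational homology.

Let $B\subset\langle\M\rangle$ consist of the simplices $\varphi$ with $\varphi(v)\in P_v$ for all $v$. By (ii), $B$ is a tower of principal fibrations with groups $P_v\cap Z^{|v|}$. So it is simply connected, with finitely generated homotopy groups. By (iii), $B\to\langle\M\rangle$ is a rational equivalence, and by (i), $M$ maps into $B$. For a prime $p$, the map $r(\varphi)=\varphi\circ\xi(p)$ preserves $B$. It multiplies each structure group by a power of $p$, so it becomes an equivalence after inverting $p$.

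Next we transfer a power of $r$ to $M$. Let $u:M_n\to B_n$ be the induced map of $n$th Postnikov stages. Its homotopy fiber $F$ has finitely many nonzero homotopy groups, all finite. The same therefore holds for the universal cover $U$ of $B\mathrm{aut}(F)$. The fibration $u$ is classified by an element of the finite set $[B_n,U]$. Choose $p$ not dividing the order of any homotopy group of $U$. Then $r$ permutes $[B_n,U]$, so some power $r^j$, $j\geq1$, fixes this element. Hence $u$ is equivalent to its pullback by $r^j$, which gives a map $f':M_n\to M_n$ with $uf'\simeq r^ju$. Since $\dim M=n$, the map $f'$ lifts to a self-map of $M$. It induces $\xi(p^j)$ on rational cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfmaps} (2)]
Let $|\deg f|\geq2$, so that $\rho(f)>1$. By Poincar\'e duality $f$ is a rational equivalence, and it induces an automorphism $F$ of $\M$. For a nonzero algebraic number $\mu$, let $\nu(\mu)$ be the average of $\log|\mu'|$ over its Galois conjugates $\mu'$. Then $\nu$ is a Galois invariant homomorphism to $\R$.

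Group the generalized eigenspaces of $F$ according to the value of $\nu$. This gives a grading of $\M$ by a finitely generated subgroup of $\R$. The grading is defined over $\Q$ and is compatible with the product and the differential. So it comes from a real cocharacter of a $\Q$-split torus, which we conjugate into $T$ and call $\xi$.

The eigenvalues of $f^*$ on $H^k(M;\Q)$ are nonzero algebraic integers, and all their conjugates have modulus at most $\rho(f)^k$. Hence $0\leq\chi(\xi)\leq k\log\rho(f)$ for $\chi\in\mathcal X_k$, while $\chi_M(\xi)=\log|\deg f|$. Also $\rho(f)\leq\lip(f)$ by part (1). Therefore
\[|\deg f|\leq\rho(f)^{a(M)}\leq\lip(f)^{a(M)}.\]
Maps of degree $\pm1$ have $\lip(f)\geq1$, so we conclude that $\alpha(M)\leq a(M)$. If $a(M)=0$, there is no map with $|\deg f|\geq2$, and we are done.

If $a(M)>0$, apply Lemma \ref{realize} to an integral multiple of a rational optimal point of \eqref{LP}. We obtain $f$ with $\deg f\geq2$ and $\deg f=\rho(f)^{a(M)}$. By part (1), $f^j$ is homotopic to a map with Lipschitz constant $\rho(f)^{j+o(j)}$, and its degree is $\rho(f)^{ja(M)}$. So $\alpha(M)\geq a(M)$.
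\end{proof}

For example, let $M^7$ be the pullback of the Hopf bundle by a degree one map $S^2\times S^2\to S^4$. If $\xi$ has weights $x,y$ on $H^2$, it has weights $2x+y$ and $x+2y$ on $H^5$, and $2x+2y$ on $H^7$. So $\alpha(M)=20/3$, in agreement with \cite{BGM}.

\section{Construction of Lipschitz maps}\label{construction}

It remains to prove Theorem \ref{technical}. We use two known results. The first is the shadowing principle; see \cite{BM} and \cite[Section 4]{BGM} for its formulation with flat forms.

\begin{thm}[{\cite[Theorem 4--1]{Ma1}}]\label{shadow}
Let $m_Y$ be a minimal model of $Y$, and let $L\geq1$. Let $f:X\to Y$ be a Lipschitz map that is $L$-Lipschitz on $A$, and let $\varphi$ be homotopic to $f^*m_Y$ rel $A$, with $\Dil(\varphi)\leq L$. Then $f$ is homotopic rel $A$ to a map $g$ with $\lip(g)\lesssim L$, and $g^*m_Y$ is homotopic to $\varphi$ rel $A$ by a homotopy $\Phi$ with $\Dil(\Phi)\lesssim L$.
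\end{thm}

The same statement holds for the model $m$. Indeed, $(\Lambda V,D)$ is isomorphic to the tensor product of a minimal model with an algebra $\Lambda(U\oplus DU)$. A fixed isomorphism changes $\Dil$ by a bounded factor, and on $U$ we define $\Phi$ by linear interpolation.

\begin{thm}[{\cite[Theorem B]{BGM}}]\label{BGMnull}
Let $Y_0$ be a formal, simply connected, compact Riemannian manifold, possibly with boundary. Then for $L\geq2$, each nullhomotopic $L$-Lipschitz map $X\to Y_0$ has a nullhomotopy with Lipschitz constant $\lesssim L(\log L)^{\dim Y_0-2}$.
\end{thm}

Since $(\Lambda V,D_0)$ has finite dimensional cohomology, it is the minimal model of a simply connected finite complex, and this complex is formal. Thicken it to a compact manifold $Y_0$, and fix a rational model map $m_0:(\Lambda V,D_0)\to\Omega(Y_0)$.

Splitting each simplex into cubes shows that every finite simplicial pair is bi-Lipschitz to a pair of complexes made of unit cubes. We give $(X,A)$ and $Y_0$ such structures.

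In this section $K\geq2$, and $\lambda$ denotes a number $(\log8K)^C$. The exponent $C$ may increase from line to line. It depends only on the models and on the dimension of the complexes involved.

\subsection{Construct homotopies of $D_0$-morphisms}

\begin{prop}\label{formal}
Let $(Z,A)$ be a pair of complexes made of unit cubes, with $\dim Z\leq n$, and let $R>0$. Let $\varphi$ be a $D_0$-morphism on $Z$ with $s(\varphi)\leq R$ and $s_K(\varphi|_A)\leq R$. Then there is a homotopy $\Phi$ rel $A$ from $\varphi$ to a morphism $\psi$, such that
\[s(\Phi)\leq\lambda R\quad\text{and}\quad s_K(\psi)\leq\lambda R.\]
\end{prop}

It is essential that $\lambda$ does not depend on the number of cells of $Z$. We therefore work one cell at a time. Put
\[P=I^k\times I,\qquad Q=(I^k\times0)\cup(\partial I^k\times I),\qquad Q'=I^k\times1.\]
Then $Q$ and $Q'$ are $k$-discs with a common boundary $\partial Q$, and $\partial P=Q\cup Q'$.

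\begin{lem}\label{cell}
Let $\chi$ be a $D_0$-morphism on $Q$ with $s(\chi)\leq R$ and $s_K(\chi|_{\partial Q})\leq R$. Then $\chi$ extends to a $D_0$-morphism $\Phi$ on $P$ with $s(\Phi)\leq\lambda R$ and $s_K(\Phi|_{Q'})\leq\lambda R$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{formal} and Lemma \ref{cell}]
The lemma for all $k\leq n$ implies the proposition in dimension $n$. Indeed, take the constant homotopy on $A$, and extend it over $e\times I$ for the remaining cubes $e$ in order of dimension. Cubes of equal dimension are treated independently, and the norms are suprema over cells. So we lose a factor $\lambda$ only once for each dimension.

We prove the lemma by induction on $k$. For $k\leq1$, the morphism $\chi$ vanishes on the generators and we extend it by zero. Let $k\geq2$, and assume the proposition in dimension $k-1$. For real $t>0$, the map $r_t(v)=t^{w(v)}v$ commutes with $D_0$, and $s_K(\varphi r_t)=t\,s_K(\varphi)$. So we may assume that $R=K$.

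\smallskip
{\bf Claim:} For $c\in C_k$, the morphism $\sigma_c$ on $S^k$ is homotopic to a morphism $\tau$ with $s_K(\tau)\leq\lambda\,s(\sigma_c)$.

Let $c_v$ be the basis of $C_k$ dual to the generators of degree $k$. We first find $\tau_v\simeq\sigma_{c_v}$ with $s_K(\tau_v)\leq\lambda$. If $\ell(v)=0$, take $\tau_v=\sigma_{c_v}$.

If $\ell(v)>0$, then $\sigma_{c_v}$ vanishes on the generators of lower degree zero, which generate the cohomology. So $c_v\in\pi_k(Y_0)\otimes\Q$ has zero Hurewicz image. A positive multiple $bc_v$ comes from a class in the kernel of the integral Hurewicz map. By Whitehead's exact sequence \cite{Whd}, this kernel is the image of $\pi_k(Y_0^{(k-1)})$. So we can fix a Lipschitz map $\gamma:S^k\to Y_0^{(k-1)}$ representing $bc_v$. By the inductive hypothesis, the restriction of $m_0$ to $Y_0^{(k-1)}$ is homotopic to a morphism $\mu$ with $s_K(\mu)\leq\lambda$. Take $\tau_v=\gamma^*\mu\, r_t$ with $t=b^{-1/w(v)}$.

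Now let $c$ be arbitrary. For each $v$ with $c(v)\neq0$, put $t=|c(v)|^{1/w(v)}\lesssim s(\sigma_c)$. Then $\tau_vr_t$ represents $|c(v)|c_v$, and its pullback by a reflection represents the negative of this class. Concatenating these finitely many morphisms, with the appropriate signs, proves the Claim.

\smallskip
We next extend $\chi|_{\partial Q}$ over $Q'$. This morphism has $\Dil\leq K$ by \eqref{compare}, and it is nullhomotopic because it extends over $Q$. By Theorem \ref{shadow}, a homotopy with $\Dil\lesssim K$ joins it to $g^*m_0$, where $g:\partial Q\to Y_0$ is nullhomotopic and $\lip(g)\lesssim K$. By Theorem \ref{BGMnull}, $g$ has a $\lambda K$-Lipschitz extension over a disc. Attaching the homotopy as a collar, we get an extension $\psi_0$ of $\chi|_{\partial Q}$ over $Q'$ with $\Dil(\psi_0)\leq\lambda K$. By \eqref{compare}, $s_K(\psi_0)\leq\lambda K$.

Finally we correct the relative homotopy class. Regard both $Q$ and $Q'$ as the cone on $\partial Q$. The difference of $\psi_0$ and $\chi$ has size at most $\lambda K$. By Lemma \ref{straighten}, it is homotopic to some $\sigma_c$ with $s(\sigma_c)\leq\lambda K$. Take $\tau$ from the Claim, and put $\psi=\psi_0\cdot\tau$. Then $s_K(\psi)\leq\lambda K$, and $\psi\simeq\chi$ rel $\partial Q$ by Section \ref{cones}.

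So the morphism $\chi\cup\psi$ on the sphere $\partial P$ is nullhomotopic. Lemma \ref{straighten} joins it to some $\sigma_{c'}$ by a homotopy of size at most $\lambda K$. Since $D_0$ is minimal and $\sigma_{c'}$ is nullhomotopic, $c'=0$. Place this homotopy on a collar of $\partial P$ and extend by zero. This is the required $\Phi$.
\end{proof}

\subsection{Construct homotopies of $D$-morphisms}

In general a $D$-morphism on $X$ need not be close to any $D_0$-morphism. On a single cell there is no obstruction, as the next lemma shows.

\begin{lem}\label{correct}
Let $Z$ be a fixed finite complex with a Lipschitz strong deformation retraction onto a subcomplex $Z'$. Let $\{\delta,\delta'\}=\{D,D_0\}$ and $R\geq1$. Let $\psi$ be a $\delta'$-morphism on $Z$ with $s(\psi)\leq R$, and let $\chi$ be a $\delta$-morphism on $Z'$ with
\[\|\chi(v)-\psi(v)|_{Z'}\|\leq R^{w(v)-1}\quad\text{for all }v.\]
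Then $\chi$ extends to a $\delta$-morphism $\tilde\chi$ on $Z$ with $\|\tilde\chi(v)-\psi(v)\|\lesssim R^{w(v)-1}$ for all $v$.
\end{lem}

\begin{proof}
Let $\pi:Z\to Z'$ be the retraction and $H$ the homotopy operator. For closed $\omega$ we have $dH\omega=\omega-\pi^*(\omega|_{Z'})$ and $(H\omega)|_{Z'}=0$.

We define $\tilde\chi(v)$ by induction on $w=w(v)$. By (M1), the form
\[\omega=\tilde\chi(\delta v)-d\psi(v)=\big(\tilde\chi(\delta v)-\psi(\delta v)\big)+\psi\big((\delta-\delta')v\big)\]
is already defined, and it is closed. Each monomial of $\delta v$ has weight at most $w$. Changing its factors one at a time shows that the first term on the right has norm $\lesssim R^{w-1}$. The second term satisfies the same bound, because $(\delta-\delta')v$ has weight at most $w-1$. Put
\[\tilde\chi(v)=\psi(v)+\pi^*\big(\chi(v)-\psi(v)|_{Z'}\big)+H\omega.\]
This form restricts to $\chi(v)$ and satisfies the required estimate. Since $\omega|_{Z'}=d(\chi(v)-\psi(v)|_{Z'})$, we have $d\tilde\chi(v)=d\psi(v)+\omega=\tilde\chi(\delta v)$.
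\end{proof}

Let $n=\dim X$. Fix an integer $J\geq2$ such that $\ell(v)\leq J$ whenever $|v|\leq n+1$.

\begin{prop}\label{onestep}
If $R\geq K^J$, then Proposition \ref{formal} also holds for $D$-morphisms.
\end{prop}

\begin{proof}
As before, it suffices to prove Lemma \ref{cell} for $D$-morphisms when $k\leq n$ and $R\geq K^J$. The assumption on $R$ is used through the inequality
\begin{equation}\label{error}
S^{w(v)-1}\leq S^{w(v)}K^{-\ell(v)}\quad\text{for }S\geq K^J\text{ and }|v|\leq n+1.
\end{equation}

Let $\chi$ be a $D$-morphism on $Q$ with $s(\chi)\leq R$ and $s_K(\chi|_{\partial Q})\leq R$. Apply Lemma \ref{correct} to the pair $(Q,\text{point})$. We get a $D_0$-morphism $\chi_0$ on $Q$ with $\|\chi_0(v)-\chi(v)\|\lesssim R^{w(v)-1}$. By \eqref{error}, $s(\chi_0)\lesssim R$ and $s_K(\chi_0|_{\partial Q})\lesssim R$.

By Lemma \ref{cell}, $\chi_0$ extends to a $D_0$-morphism $\Phi_0$ on $P$ with $s(\Phi_0)\leq S$ and $s_K(\Phi_0|_{Q'})\leq S$, where $S=\lambda R$. Since $w(v)\geq2$, we can increase $\lambda$ so that $\|\chi_0(v)-\chi(v)\|\leq S^{w(v)-1}$.

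Now apply Lemma \ref{correct} to the pair $(P,Q)$. It extends $\chi$ to a $D$-morphism $\Phi$ on $P$ with $\|\Phi(v)-\Phi_0(v)\|\lesssim S^{w(v)-1}$. By \eqref{error}, $s(\Phi)\lesssim S$ and $s_K(\Phi|_{Q'})\lesssim S$.
\end{proof}

\subsection{Proof of Theorem \ref{technical}}

Write $\lambda(K)\geq1$ for the factor in Proposition \ref{onestep}, which is now fixed. For a positive integer $N$, let $X_N$ be obtained by dividing each cube of $X$ into cubes of side $1/N$ and multiplying the metric by $N$. It is again made of unit cubes. Passing from $X$ to $X_N$ divides the norm of a $k$-form by $N^k$. Since $w(v)=|v|+\ell(v)$,
\begin{equation}\label{rescale}
s_K(\varphi)\text{ measured on }X_N\ =\ \frac1N\,s_{NK}(\varphi)\text{ measured on }X.
\end{equation}

\begin{proof}[Proof of Theorem \ref{technical}]
After multiplying $L$ by a constant, we may assume that $\Dil(\varphi|_A)\leq L$. Choose $R_*$ so large that for every $R\geq R_*$ the integer $K=\lfloor R^{1/J}\rfloor$ satisfies
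\begin{equation}\label{gain}
K\geq2\quad\text{and}\quad\lambda(K)R/K\leq R^{1-\frac1{2J}}.
\end{equation}

We construct $D$-morphisms $\varphi_i\simeq\varphi$ rel $A$, integers $N_i$, and numbers $R_i\geq1$, such that
\[s_{N_i}(\varphi_i)\leq N_iR_i\quad\text{and}\quad N_iR_i\geq L.\]
Start with $\varphi_0=\varphi$, $N_0=1$ and $R_0=L$, and stop as soon as $R_i<R_*$.

Suppose $R_i\geq R_*$, and put $K_i=\lfloor R_i^{1/J}\rfloor$. By \eqref{compare},
\[s_{N_iK_i}(\varphi_i|_A)\leq\max\{N_iK_i,L\}\leq N_iR_i.\]
So by \eqref{rescale}, Proposition \ref{onestep} applies to $\varphi_i$ on $X_{N_i}$, with $R=R_i$ and $K=K_i$. Let $\varphi_{i+1}$ be the resulting morphism, and put
\[N_{i+1}=N_iK_i,\qquad R_{i+1}=\lambda(K_i)R_i/K_i.\]
Then $s_{N_{i+1}}(\varphi_{i+1})\leq\lambda(K_i)N_iR_i=N_{i+1}R_{i+1}$, as required. The homotopy from $\varphi_i$ to $\varphi_{i+1}$, regarded as a morphism on $X\times[0,1/N_i]$, has size at most $N_{i+1}R_{i+1}$.

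By \eqref{gain}, $\log R_i\leq(1-\frac1{2J})^i\log L$. So the process stops after $p\lesssim\log\log(L+2)$ steps. Since $K_i\leq L$ for all $i$,
\[L':=N_pR_p=L\prod_{i<p}\lambda(K_i)\leq L(\log8L)^{Cp}\leq\Theta(L).\]
The lengths $1/N_i$ add up to at most $2$. Hence the homotopies concatenate to a homotopy rel $A$ from $\varphi$ to $\varphi_p$ of size $\lesssim L'$.

At the last stage,
\[\|\varphi_p(v)\|\leq(N_pR_p)^{w(v)}N_p^{-\ell(v)}\leq R_*^{w(v)}N_p^{|v|},\]
so $\Dil(\varphi_p)\lesssim N_p\leq L'$. By Theorem \ref{shadow}, $f$ is homotopic rel $A$ to a map $g$ with $\lip(g)\lesssim L'$. This proves (1). The same theorem joins $g^*m$ to $\varphi_p$ rel $A$ by a homotopy with $\Dil\lesssim L'$, which has size $\lesssim L'$ by \eqref{compare}. Concatenating it with the homotopy between $\varphi_p$ and $\varphi$ proves (2).
\end{proof}

\begin{thebibliography}{DLWWW}

\bibitem[BGM]{BGM} A. Berdnikov, L. Guth, F. Manin, {\it Degrees of maps and multiscale geometry}, Forum Math. Pi 12 (2024), Paper No. e2.

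\bibitem[BM]{BM} A. Berdnikov, F. Manin, {\it Scalable spaces}, Invent. Math. 229 (2022), 1055--1100.

\bibitem[DLWWW]{DLWWW} J. R. Duan, J. F. Lin, S. C. Wang, Z. Z. Wang, D. Y. Wei, {\it Flexible exponent of geometric 3-manifolds, Legendrian maps of Seifert spaces}, preprint, 2026.

\bibitem[El]{El} R. Elliott, {\it Iterated integrals in quantitative topology}, preprint, 2020.

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, {\it Rational homotopy theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem[Gr1]{Gr1} M. Gromov, {\it Homotopical effects of dilatation}, J. Differential Geom. 13 (1978), 303--310.

\bibitem[Gr2]{Gr2} M. Gromov, {\it Quantitative homotopy theory}, Prospects in mathematics (Princeton, 1996), Amer. Math. Soc., 1999, 45--49.

\bibitem[HS]{HS} S. Halperin, J. Stasheff, {\it Obstructions to homotopy equivalences}, Adv. Math. 32 (1979), 233--279.

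\bibitem[LSW]{LSW} J. Lin, H. Sun, Z. Wang, {\it Flexible exponents of non-geometric 3-manifolds}, arXiv:2604.23965.

\bibitem[Ma1]{Ma1} F. Manin, {\it Plato's cave and differential forms}, Geom. Topol. 23 (2019), 3141--3202.

\bibitem[Ma2]{Ma2} F. Manin, {\it Positive weights and self-maps}, Proc. Amer. Math. Soc. 150 (2022), 4557--4566.

\bibitem[Sp]{Sp} T. A. Springer, {\it Linear algebraic groups}, second edition, Birkh\"auser, 1998.

\bibitem[Whd]{Whd} J. H. C. Whitehead, {\it A certain exact sequence}, Ann. of Math. (2) 52 (1950), 51--110.

\bibitem[Whi]{Whi} H. Whitney, {\it Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
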